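\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Failure of uniform pointwise bounds]
{Failure of uniform pointwise bounds and of relative property $(T)$ on uniformly convex Banach spaces}
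\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a connected Lie group and $G$ a closed connected semisimple subgroup with finite center, all of whose simple factors have real rank at most one. We construct an isometric representation of $S$ on a uniformly convex Banach space whose matrix coefficients vanish at infinity and in which $G$ has almost invariant vectors. It follows that the uniform pointwise bounds for unitary representations of $G\ltimes V$ have no analogue on uniformly convex spaces, and that the pair $(SL(2,\ZZ)\ltimes\ZZ^2,\ZZ^2)$ fails relative property $(T)$ on such a space. It also follows that the spectral gap conjecture of Bader and Sauer for rank one subgroups is false in every simple Lie group of higher rank with finite center. As a further application, a closed connected linear group acts properly by affine isometries on a uniformly convex space if and only if it has no simple factor of real rank at least two.
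\end{abstract}

\maketitle

\section{Introduction and main results}
Let $G$ be a connected reductive real Lie group whose commutator subgroup has finite center, and let $K$ be a maximal compact subgroup of $G$. The letter $G$ always denotes a group of this kind. Banach spaces are complex and representations are strongly continuous. A uniformly bounded representation $\pi$ on a Banach space $E$ is \emph{mixing} if its matrix coefficients $s\mapsto\langle\pi(s)v,w\rangle$, $v\in E$, $w\in E^*$, vanish at infinity. It \emph{has almost invariant vectors} if there are unit vectors $v_j$ with $\norm{\pi(s)v_j-v_j}\to0$ uniformly on compact sets.

\subsection{Semidirect products and Banach representations}
Suppose that $G$ is semisimple and non-compact, and let $\rho$ be a representation of $G$ on a finite dimensional real vector space $V\neq0$. Following Wang \cite{Wang}, call $\rho$ \emph{excellent} if no non-compact simple factor of $G$ fixes a non-zero vector. For such $\rho$, the main theorem of \cite{Wang} gives an integer $m$ such that
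\begin{align}\label{eq:wang}
\abs{\langle\pi(g)v,w\rangle}\leq\Xi_G(g)^{1/m},\qquad g\in G,
\end{align}
for every unitary representation $\pi$ of $G\ltimes_\rho V$ without non-zero $V$-fixed vectors and all $K$-fixed unit vectors $v,w$. Here $\Xi_G$ is the Harish-Chandra function. This is a quantitative form of relative property $(T)$ for the pair $(G\ltimes_\rho V,V)$. The basic case is $SL(2,\RR)\ltimes\RR^2$ \cite{HT}. Through subgroups of this kind one shows that a unitary representation of a higher rank simple group without invariant vectors has a spectral gap on rank one subgroups. This is the classical route to property $(T)$ and to the bounds of Oh \cite{Oh}.

Bader, Furman, Gelander and Monod carried this argument over to $L^p$-spaces \cite[Lemma 5.4]{BFGM}, and conjectured that higher rank groups have the fixed point property on all super-reflexive spaces. Over non-archimedean fields the conjecture follows from work of Lafforgue \cite{Laf} and Liao \cite{Liao}. Over $\RR$ it was proved by de Laat and de la Salle \cite{LS}, after a breakthrough of Oppenheim \cite{Opp}. Yao \cite{Yao} has recently obtained strong Banach property $(T)$ for $SL(3,\RR)$. The proofs of the conjecture do not go through relative property $(T)$ for $G\ltimes_\rho V$, and to our knowledge two questions have remained open.
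\begin{enumerate}
\item Does the pair $(G\ltimes_\rho V,V)$ have relative property $(T)$ on all uniformly convex spaces, and does some bound like \eqref{eq:wang} hold there?
\item Let a higher rank simple group act isometrically on a super-reflexive space, without non-zero invariant vectors. Do the rank one subgroups attached to the simple roots act without almost invariant vectors?
\end{enumerate}
Bader and Sauer conjecture a positive answer to the second question \cite[Conjecture 68]{BS}, and show that it would imply higher property $(T)$ with super-reflexive coefficients. We show that both questions have negative answers.

\subsection{Main results}
A Banach space is \emph{$q$-uniformly convex} if for some $c>0$ and all $x,y$,
\begin{align}\label{eq:quc}
\Bigl\lVert\frac{x+y}{2}\Bigr\rVert^q+c\norm{x-y}^q\leq\frac{\norm{x}^q+\norm{y}^q}{2}.
\end{align}
Such a space is uniformly convex, hence super-reflexive.

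\begin{definition}
We say that $G$ \emph{has no higher rank factor} if all its simple factors have real rank at most one. In that case
\[
G/K=X_1\times\dots\times X_l\times\RR^k,
\]
where the $X_i$ are rank one symmetric spaces, normalized to have maximal sectional curvature $-1$. Let $h_i$ be the volume entropy of $X_i$, and set $p_G=\max\{2,h_1,\dots,h_l\}$.
\end{definition}

\begin{theorem}\label{th:main}
Let $G$ be a closed subgroup of a connected Lie group $S$. Suppose that $G$ has no higher rank factor, and let $q>p_G$. Then $S$ has a mixing isometric representation on a $q$-uniformly convex Banach space whose restriction to $G$ has almost invariant vectors.
\end{theorem}

For $G=SL(2,\RR)$ or $SL(2,\CC)$ every $q>2$ is allowed, while Hilbert spaces have $q=2$. Taking $S=G\ltimes_\rho V$ answers the first question.

\begin{theorem}\label{th:semi}
Let $G$ be semisimple and let $\rho$ be a representation of $G$ on a finite dimensional real vector space $V\neq0$.
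\begin{enumerate}
\item If $G$ has no higher rank factor, then $G\ltimes_\rho V$ has a mixing isometric representation $\pi$ on a uniformly convex space $E$ with almost invariant vectors. In particular $E^V=0$, and there are $K$-fixed unit vectors $v_j\in E$, $w_j\in E^*$ such that
\[
\langle\pi(s)v_j,w_j\rangle\to1\quad\text{uniformly on compact subsets of }G\ltimes_\rho V.
\]
Moreover, $G\ltimes_\rho V$ acts properly by affine isometries on a uniformly convex space.
\item If $G$ has a higher rank factor and $\rho$ is excellent, then no isometric representation of $G\ltimes_\rho V$ on a uniformly convex space $E$ with $E^V=0$ has almost invariant vectors.
\end{enumerate}
\end{theorem}

Part (2) is a short consequence of \cite{LS}, and shows that the rank condition in (1) is the right one. By (1), no function taking a value below $1$ can replace the right side of \eqref{eq:wang}, even if it may depend on the representation. By restriction, $SL(2,\ZZ)\ltimes\ZZ^2$ acts properly on a uniformly convex space, and the pair $(SL(2,\ZZ)\ltimes\ZZ^2,\ZZ^2)$ fails relative property $(T)$ on such a space.

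Taking $S$ simple answers the second question.

\begin{corollary}\label{cor:BS}
Let $S$ be a connected simple Lie group with finite center and real rank at least two, and let $G$ be any connected simple subgroup of real rank one. Then $S$ has an isometric representation on a uniformly convex space in which $G$ has almost invariant vectors but no non-zero invariant vector. Hence \cite[Conjecture 68]{BS} is false for $S$.
\end{corollary}

This does not refute the cohomological statement that Bader and Sauer derive from their conjecture.

The connected Lie groups that act properly on a Hilbert space are those locally isomorphic to a direct product of an amenable group and groups $SO(n,1)$ and $SU(n,1)$ \cite[Chapter 4]{CCJJV}. Relative property $(T)$ is what forces the product to be direct. On uniformly convex spaces only the rank matters.

\begin{theorem}\label{th:class}
Let $H$ be a closed connected subgroup of $S=GL(m,\RR)^0$. The following are equivalent.
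\begin{enumerate}
\item[(a)] Every simple factor of $H/\operatorname{Rad}(H)$ has real rank at most one.
\item[(b)] $S$ has a mixing isometric representation on a uniformly convex space in which $H$ has almost invariant vectors.
\item[(c)] $H$ acts properly by affine isometries on a uniformly convex space.
\end{enumerate}
\end{theorem}

For simple groups of rank one, (c) was known, with an $L^p$-space \cite{Yu,CTV}.

The proof of Theorem \ref{th:main} has two parts. In Section \ref{sec:renorm} we renorm a multiple of the regular representation of $G$ so that it acquires a nearly invariant vector, with a modulus of convexity that does not deteriorate. This part is modelled on the uniformly bounded representations of Pytlik and Szwarc \cite{PS}, and on the Sobolev realizations of Astengo, Cowling and Di Blasio \cite{ACD} and of Boucher and \v{S}pakula \cite{BoS}. We replace their scalar parameter by a non-normal matrix, which keeps the representation equivalent to a multiple of the regular one.

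In Sections \ref{sec:leaves} and \ref{sec:proof} we extend this representation from $G$ to $S$. Induction would lose the nearly invariant vector, because $G$ distorts neighborhoods of the base point of $S/G$. We use instead a norm averaged over a very long range of scales, which hardly notices a bounded distortion. The error is measured by an $\ell^1$-norm, and an interpolation space absorbs it. We treat real groups only.

\section{Preliminaries on Banach spaces}
For $2\leq q<\infty$, we say that a norm \emph{satisfies $(C_q)$} if Clarkson's inequality
\[
\norm{x+y}^q+\norm{x-y}^q\leq2^{q-1}\bigl(\norm{x}^q+\norm{y}^q\bigr)
\]
holds. This implies \eqref{eq:quc}, and it passes to subspaces and $\ell^q$-sums. An $L^p$-space with $p\geq2$ satisfies $(C_p)$. The next two lemmas are standard; compare \cite{CR} and \cite[Proposition 2.3]{BFGM}.

\begin{lemma}\label{le:interp}
Let $2\leq p<q$ and $\theta=1-p/q$. Let $\cB$ be a closed subspace of an $L^p$-space, $\cA$ a Banach space continuously embedded in $\cB$, and $\cY=[\cB,\cA]_\theta$ the complex interpolation space.
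\begin{enumerate}
\item $\cB$ and $\cY$ satisfy $(C_q)$.
\item For $f\in\cA$ we have $\norm{f}_\cY\leq\norm{f}_\cB^{1-\theta}\norm{f}_\cA^\theta$.
\item For $f\in\cY$ and $\delta>0$ we can write $f=f_0+f_1$ with
\[
\norm{f_0}_\cB+\delta\norm{f_1}_\cA\leq C_\theta\,\delta^\theta\norm{f}_\cY,
\]
where $C_\theta$ depends only on $\theta$.
\item A mixing isometric representation of a Lie group on $\cB$ which preserves $\cA$ and its norm restricts to a mixing isometric representation on $\cY$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $(x,y)\mapsto(x+y,x-y)$ has norm at most $2^{1-1/p}$ on $\ell^p_2(\cB)$, and at most $2$ on $\ell^\infty_2(\cA)$. By interpolation it has norm at most $2^{1-1/q}$ on $\ell^q_2(\cY)$. The same applies with $\cA=\cB$, and this proves (1). Statements (2) and (3), and the density of $\cA$ in $\cY$, are in \cite[Chapter 4]{BL}.

In (4), the action on $\cY$ is isometric by interpolation. It is strongly continuous by (2) and density; no continuity on $\cA$ is needed. Let $s_j\to\infty$ and $f\in\cY$. Every weak cluster point of $s_jf$ in $\cY$ is a weak cluster point in $\cB$, and so is zero. As $\cY$ is reflexive, $s_jf\to0$ weakly in $\cY$.
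\end{proof}

\begin{lemma}\label{le:sum}
Let $\pi_j$, $j\geq1$, be mixing representations of a Lie group on spaces satisfying $(C_q)$, with $\norm{\pi_j(s)}\leq L$ for all $j$ and $s$. Then their $\ell^q$-sum $\pi$ is mixing, and it is isometric for an equivalent $q$-uniformly convex norm.
\end{lemma}
\begin{proof}
Continuity and mixing follow from the density of finite sums. The norm $\norm{x}_*=\sup_s\norm{\pi(s)x}$ is invariant, and $L^{-1}\norm{x}_*\leq\norm{\pi(s)x}\leq\norm{x}_*$ for all $s$. Applying $(C_q)$ to $\pi(s)x$ and $\pi(s)y$ gives
\[
\norm{\pi(s)(x+y)}^q+L^{-q}\norm{x-y}_*^q\leq2^{q-1}\bigl(\norm{x}_*^q+\norm{y}_*^q\bigr).
\]
Take the supremum over $s$.
\end{proof}

\section{Preliminaries on rank one symmetric spaces}\label{sec:geom}
Let $X$ be a rank one symmetric space with maximal curvature $-1$ and volume entropy $h$, and fix $p>\max\{2,h\}$. Then $\int_Xe^{-p\,d(o,z)}dz<\infty$ for $o\in X$. In this section and the next, $c$ and $C$ denote positive constants depending only on the symmetric space and on $p$.

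For $o\in X$ put $b_o=d(o,\cdot)$. For $\omega\in\partial X$ let $b_\omega$ be a Busemann function, decreasing towards $\omega$. These functions are convex, and their differentials have norm one away from $o$. For distinct $\xi,\xi'\in X\cup\partial X$, let $[\xi,\xi']$ be the geodesic joining them. Then
\begin{align}\label{eq:angle}
\abs{db_\xi-db_{\xi'}}(z)\leq Ce^{-d(z,[\xi,\xi'])}.
\end{align}
Indeed, let $z_0$ be the projection of $z$ to $[\xi,\xi']$. By comparison with the hyperbolic plane, the angle at $z$ between $z_0$ and either endpoint is at most $\arcsin\bigl(1/\cosh d(z,z_0)\bigr)$.

Let $\gamma$ be a geodesic line with $\gamma(-\infty)=\omega$, and let $a_t$ be the transvection along $\gamma$ with $a_t\gamma(0)=\gamma(t)$. We shall use the following facts.
\begin{enumerate}
\item[(G1)] We have $b_\omega(a_tz)=b_\omega(z)+t$. The tube $\{d(\cdot,\gamma)\leq2\}$ is swept out by the translates under $a_t$ of the normal disc at $\gamma(0)$. Its volume measure is the product of $dt$ and a smooth positive measure on the disc. In this tube the curves $t\mapsto a_tz$ have speed at most $C$.
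\item[(G2)] Let $z(r)$, $r\geq0$, be a unit speed ray leaving $\gamma$ orthogonally. Then $b_\omega(z(r))$ is non-decreasing, being convex with derivative zero at $r=0$.
\item[(G3)] In polar normal coordinates around $\gamma$, the volume density $j(r)$ along such a ray satisfies $c\leq j(r)\leq Ce^{hr}$ for $r\geq1$.
\end{enumerate}
In (G3), the lower bound holds in non-positive curvature. The upper bound follows from the Jacobi equation: in a parallel frame it reads $Y''=BY$, with $B$ constant and positive and $\operatorname{tr}\sqrt B=h$.

\section{Renorming the regular representation of $G$}\label{sec:renorm}
We give $\CC^N$ the $\ell^p$-norm, written $\abs{\cdot}$. Groups act on functions by $(gw)(x)=w(g^{-1}x)$. The first step towards Theorem \ref{th:main} is the following.

\begin{proposition}\label{po:W}
Suppose that $G$ has no higher rank factor and that $p>p_G$. There is $C_0\geq1$, depending only on $G$ and $p$, with the following property. For every compact $Q\subset G$ and every $\epsilon>0$ there are an integer $N$, a $G$-invariant norm $\norm{\cdot}_W$ on $W=L^p(G;\CC^N)$ equivalent to the usual norm, a compact set $Q_0\subset G$ and a number $\epsilon_0>0$ such that:
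\begin{enumerate}
\item[(W1)] There is a norm $\norm{\cdot}'$ with $\norm{\cdot}'\leq\norm{\cdot}_W\leq C_0\norm{\cdot}'$ for which $W$ is isometric to a subspace of an $L^p$-space.
\item[(W2)] There is $w_0\in C_c^\infty(G;\CC^N)$ with $\norm{w_0}_W=1$ and $\norm{gw_0-w_0}_W\leq\epsilon$ for all $g\in Q$.
\item[(W3)] Let $(\chi_t)$ be a jointly measurable family of bounded functions on $G$, indexed by a $\sigma$-finite measure space. Suppose that for all $g\in G$ and $u\in Q_0$,
\[
\tfrac12\leq\norm{\chi_t(g)}_{L^p(dt)}\leq2,\qquad\norm{\chi_t(gu)-\chi_t(g)}_{L^p(dt)}\leq\epsilon_0.
\]
Then for all $w\in W$,
\[
C_0^{-p}\norm{w}_W^p\leq\int\norm{\chi_tw}_W^p\,dt\leq C_0^p\norm{w}_W^p.
\]
\end{enumerate}
\end{proposition}

The constant of equivalence with the usual norm may depend on $Q$ and $\epsilon$. We first work on one rank one space $X$, in the notation of Section \ref{sec:geom}.

\subsection{A non-normal matrix}
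Let $T$ be the backward shift on $\ell^p(\NN)$, so that $(Tu)_i=u_{i+1}$, and put
\[
A=(1-T)^{1/2}=1-\sum_{i\geq1}c_iT^i.
\]
Here $c_i\geq0$ and $\sum c_i=1$. Hence $\norm{A}\leq2$, and $\norm{e^{-tA}}\leq1$ for $t\geq0$. The span $\CC^N$ of the first $N$ basis vectors is invariant under $T$, and $A-1$ is nilpotent on it. Therefore
\begin{align}\label{eq:decay}
\abs{e^{-tA}u}\leq C_N(1+t)^Ne^{-t}\abs{u},\qquad u\in\CC^N,\ t\geq0.
\end{align}
Put
\[
[u]=\Bigl(\int_0^\infty\abs{Ae^{-tA}u}^pdt\Bigr)^{1/p}.
\]

\begin{lemma}\label{le:A}
\begin{enumerate}
\item For all $N$ and all $f\in W^{1,p}(\RR;\CC^N)$, we have $\norm{Af}_p\leq C\norm{f'+Af}_p$.
\item For every $\epsilon>0$ there are $N$ and $u\in\CC^N$ with $\abs{Au}+[Au]<\epsilon[u]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume that $f\in C_c^\infty$. After Fourier transform in $t$, the function $Af$ is obtained from $f'+Af$ by applying $m_\xi(T)$, where
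\[
m_\xi(\zeta)=\frac{\sqrt{1-\zeta}}{i\xi+\sqrt{1-\zeta}}
\]
is bounded and holomorphic in the unit disc. So the map $f'+Af\mapsto Af$ is a compression of the Fourier multiplier on $L^p(\RR\times\ZZ)$ with symbol
\[
m(\xi,\phi)=\frac{a(\phi)}{i\xi+a(\phi)},\qquad a(\phi)=\sqrt{1-e^{i\phi}}.
\]
Since $\abs{\arg a}\leq\pi/4$, we have $\abs{i\xi+a}\geq c(\abs{\xi}+\abs{a})$. Also $\abs{\phi a'(\phi)}\leq C\abs{a(\phi)}$ for $0<\abs{\phi}\leq3\pi/2$. Thus $\xi^i\phi^j\partial_\xi^i\partial_\phi^jm$ is bounded in this range for $i,j\in\{0,1\}$. By the Marcinkiewicz theorem \cite[Chapter IV]{Stein}, $m\cdot1_{\abs{\phi}\leq\pi}$ is a multiplier of $L^p(\RR^2)$. Sampling at the integers identifies the functions in $L^p(\RR)$ with spectrum in $[-\pi,\pi]$ with $\ell^p(\ZZ)$. Hence $m$ is a multiplier of $L^p(\RR\times\ZZ)$.

(2) For $u\in\CC^N$, apply (1) to the function equal to $e^{-tA}u$ for $t\geq0$ and to $\max\{1+t,0\}u$ for $t\leq0$. This gives $[u]\leq C\abs{u}$. By Fatou's lemma the same bound holds on $\ell^p(\NN)$, so $[\cdot]$ is a continuous seminorm. For $0<\kappa<1$, the vector $u=\bigl((1-\kappa^2)^i\bigr)_i$ satisfies $Au=\kappa u$, and
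\[
\frac{\abs{Au}+[Au]}{[u]}=(p\kappa)^{1/p}+\kappa.
\]
Take $\kappa$ small and truncate $u$.
\end{proof}

\subsection{Twisted gradients}
For $\omega\in\partial X$ and $F\in W^{1,p}(X;\CC^N)$ put
\[
\nabla_\omega F=dF+db_\omega\otimes AF.
\]
Using an orthonormal frame on $X$, we regard $\nabla_\omega F$ as a function with values in $\CC^{N\dim X}$. A change of frame changes its norm by a factor of at most $C$.

\begin{lemma}\label{le:hardy}
For all $N$, all $\omega,\omega'\in\partial X$ and all $F\in W^{1,p}(X;\CC^N)$,
\[
\norm{\nabla_{\omega'}F}_p\leq C\norm{\nabla_\omega F}_p.
\]
Consequently $\norm{\nabla_\omega(gF)}_p\leq C\norm{\nabla_\omega F}_p$ for every isometry $g$ of $X$.
\end{lemma}
\begin{proof}
We may assume that $F\in C_c^\infty$ and $\omega\neq\omega'$. Let $\gamma$ be the geodesic from $\omega$ to $\omega'$, and let $r=d(\cdot,\gamma)$. By \eqref{eq:angle} it suffices to prove
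\begin{align}\label{eq:hardy}
\int_Xe^{-pr}\abs{AF}^p\leq C\int_X\abs{\nabla_\omega F}^p.
\end{align}
For $z$ in the tube $\{r\leq2\}$ put $f(t)=F(a_tz)$. By (G1), $f'+Af$ is the value of $\nabla_\omega F$ on the velocity of $t\mapsto a_tz$. Apply Lemma \ref{le:A}(1) and integrate over the normal disc. We get
\begin{align}\label{eq:tube}
\int_{r\leq2}\abs{AF}^p\leq C\int_X\abs{\nabla_\omega F}^p.
\end{align}
Now let $z(r)$ be a normal ray and $b(r)=b_\omega(z(r))$. Then
\[
\frac{d}{dr}\bigl(e^{b(r)A}F(z(r))\bigr)=e^{b(r)A}\,\nabla_\omega F(\dot z(r)).
\]
By (G2), $e^{-(b(r)-b(r'))A}$ is a contraction for $r'\leq r$. Hence for $r_0\leq r$,
\[
\abs{AF(z(r))}\leq\abs{AF(z(r_0))}+2\int_{r_0}^r\abs{\nabla_\omega F(\dot z(r'))}\,dr'.
\]
Average over $r_0\in[1,2]$, and use H\"older's inequality and the lower bound in (G3). For $r\geq2$ we obtain
\[
\abs{AF(z(r))}^p\leq Cr^p\Bigl(\int_1^2\abs{AF}^pj\,dr'+\int_1^\infty\abs{\nabla_\omega F}^pj\,dr'\Bigr),
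\]
the integrals being taken along the ray. Multiply by $e^{-pr}j(r)\leq Ce^{(h-p)r}$, and integrate over $r\geq2$ and over all normal rays. Together with \eqref{eq:tube}, this gives \eqref{eq:hardy}.
\end{proof}

\begin{lemma}\label{le:almost}
Fix $o\in X$ and $\omega\in\partial X$. For all $R,\epsilon>0$ there are $N$ and $F\in C_c^\infty(X;\CC^N)$ such that $\norm{\nabla_\omega F}_p=1$, and $\norm{\nabla_\omega(gF-F)}_p\leq\epsilon$ for every isometry $g$ with $d(o,go)\leq R$.
\end{lemma}
\begin{proof}
For $u\in\CC^N$ put $F_o=e^{-b_oA}u$. By \eqref{eq:decay} and $p>h$, this function lies in $W^{1,p}$. We have $gF_o=F_{go}$ and
\[
\nabla_\omega F_o=(db_\omega-db_o)\otimes Ae^{-b_oA}u.
\]
Let $\gamma$ be the geodesic with $\gamma(0)=o$ and $\gamma(-\infty)=\omega$.

We first bound $\nabla_\omega F_o$ from below. Let $z$ lie in the normal disc of radius one at $o$. Along the curve $a_{-t}z$, $t\geq0$, the function $b_\omega$ decreases at unit rate. On the other hand $b_o(a_{-t}z)=d(\gamma(t),z)$ is non-decreasing and at most $t+1$. So $\abs{db_\omega-db_o}\geq c$ on these curves, by (G1). As $\abs{Ae^{-tA}u}$ is non-increasing in $t$, we get
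\begin{align}\label{eq:lower}
\norm{\nabla_\omega F_o}_p^p\geq c\int_1^\infty\abs{Ae^{-tA}u}^pdt\geq c\bigl([u]^p-\abs{Au}^p\bigr).
\end{align}

Next let $t(z)$ be the distance from $o$ to the projection of $z$ on $[o,\omega]$. On the set $\{i\leq t(z)<i+1\}$ we have $b_o(z)\geq i$ and $d(z,[o,\omega])\geq d(z,\gamma(-i))-1$. By \eqref{eq:angle}, every non-increasing function $\varphi\geq0$ therefore satisfies
\begin{align}\label{eq:upper}
\int_X\varphi(b_o)\abs{db_\omega-db_o}^p\leq C\sum_{i\geq0}\varphi(i)\leq C\Bigl(\varphi(0)+\int_0^\infty\varphi\Bigr).
\end{align}
For $d(o,o')\leq R$ write
\begin{align*}
\nabla_\omega(F_{o'}-F_o)&=(db_o-db_{o'})\otimes Ae^{-b_{o'}A}u\\
&\quad+(db_\omega-db_o)\otimes A\bigl(e^{-b_{o'}A}-e^{-b_oA}\bigr)u.
\end{align*}
By \eqref{eq:angle}, the first term has norm at most $C_R\abs{Au}$. In the second term,
\[
\abs{A(e^{-b_{o'}A}-e^{-b_oA})u}\leq Re^{2R}\abs{A^2e^{-b_oA}u}.
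\]
Using \eqref{eq:upper} with $\varphi(t)=\abs{A^2e^{-tA}u}^p$, we find
\[
\norm{\nabla_\omega(F_{o'}-F_o)}_p\leq C_R\bigl(\abs{Au}+[Au]\bigr),
\]
with $C_R$ independent of $N$ and $u$. By Lemma \ref{le:A}(2) and \eqref{eq:lower}, the right side can be made an arbitrarily small multiple of $\norm{\nabla_\omega F_o}_p$. It remains to approximate $F_o$ in $W^{1,p}$ by a function in $C_c^\infty$ and to normalize.
\end{proof}

\subsection{Proof of Proposition \ref{po:W}}
Now let $X=G/K=X_1\times\dots\times X_l\times\RR^k$, with base point $o$. Fix points $\omega_i\in\partial X_i$ and a small number $\epsilon_1>0$. On each $X_i$ take $N_i$ and $F_i$ from Lemma \ref{le:almost}, with error $\epsilon_1$ for all $g\in Q$. Take also $F_0\in C_c^\infty(\RR^k)$ with $\norm{F_0}_p=1$ and $\norm{gF_0-F_0}_p\leq\epsilon_1$ for $g\in Q$. Put $N=N_1\cdots N_l$ and
\[
\cD_0=\nabla_{\omega_1}\otimes\dots\otimes\nabla_{\omega_l}\otimes1,\qquad F=F_1\otimes\dots\otimes F_l\otimes F_0.
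\]
Apply Lemma \ref{le:hardy} in one variable at a time and use Fubini's theorem. This gives $\norm{\cD_0(gf)}_p\leq C\norm{\cD_0f}_p$ for all $g\in G$ and $f\in C_c^\infty(X;\CC^N)$. Also $\norm{\cD_0F}_p=1$, and $\norm{\cD_0(gF-F)}_p\leq(1+\epsilon_1)^{l+1}-1$ for $g\in Q$.

Let $\psi\in C_c^\infty(G)$ be a bi-$K$-invariant probability density. For $w\in W$ put
\[
\bar w(go)=\int_Gw(gu)\psi(u)\,du,\qquad\cD w(g)=(\cD_0\bar w)(go).
\]
We normalize Haar measure so that it projects to the volume of $X$. Then
\[
\cD w(g)=\int_{Q_0}\mathcal K(g,u)w(gu)\,du,
\]
where $Q_0=\operatorname{supp}\psi$ and $\mathcal K$ is a bounded matrix valued kernel. So $\cD$ is bounded on $L^p$. Since $w\mapsto\bar w$ is equivariant, we have $\norm{\cD(gw)}_p\leq C\norm{\cD w}_p$ for all $g$ and $w$.

Put $w_0(g)=F(go)$. If $\psi$ is supported close to $K$, then $\bar w_0$ is close to $F$ in $C_c^\infty$. Fix such a $\psi$ and a small $\tau>0$, and define
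\[
\norm{w}'=\norm{(\cD w,\tau w)}_p,\qquad\norm{w}_W=\sup_{g\in G}\norm{gw}'.
\]
Then $\norm{\cdot}'\leq\norm{\cdot}_W\leq C\norm{\cdot}'$, which gives (W1). If $\epsilon_1$, $\psi$ and $\tau$ are chosen in this order, a multiple of $w_0$ satisfies (W2).

For (W3), the function $(t,g)\mapsto\chi_t(g)(\cD w(g),\tau w(g))$ has $L^p$-norm between $\frac12\norm{w}'$ and $2\norm{w}'$. Moreover,
\[
\cD(\chi_tw)(g)-\chi_t(g)\cD w(g)=\int_{Q_0}\mathcal K(g,u)\bigl(\chi_t(gu)-\chi_t(g)\bigr)w(gu)\,du.
\]
By Minkowski's inequality, the norm of this function in $L^p(dt\,dg)$ is at most $\epsilon_0\norm{\mathcal K}_\infty\operatorname{vol}(Q_0)\norm{w}_p$. For small $\epsilon_0$ this is at most $\frac14\norm{w}'$. Hence
\[
\tfrac14\norm{w}'\leq\Bigl(\int(\norm{\chi_tw}')^p\,dt\Bigr)^{1/p}\leq3\norm{w}',
\]
and (W3) follows with $C_0=4C$. \qed

\section{Analysis on the cosets of $G$}\label{sec:leaves}
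\subsection{Notation}\label{sec:notation}
In this section and the next, $S$, $G$ and $q$ are as in Theorem \ref{th:main}, and $p_G<p<q$. We fix $Q$ and $\epsilon$, and the data given by Proposition \ref{po:W}. Put $M=S/G$ and $n=\dim M$. Replacing $S$ by $S\times\RR$ if necessary, we assume that $n\geq1$. We write $dt$ for a \emph{right} Haar measure on $S$.

We call a coset $y=sG\subset S$ a \emph{leaf}. For a function $\mu$ on $y$ with values in $\CC^N$, put
\[
\norm{\mu}_W=\norm{\mu(s\,\cdot)}_W,\qquad\norm{\mu}_{1,p}=\norm{\mu(s\,\cdot)}_{W^{1,p}(G)},
\]
where the Sobolev norm is defined by left invariant vector fields. Neither norm depends on the choice of $s\in y$, and both are preserved by left translations of $S$.

Let $\cM$ be the space of functions $\mu:S\to\CC^N$ which vanish outside finitely many leaves, and whose restriction $\mu_y$ to each leaf is smooth with compact support. The group $S$ acts on $\cM$ by left translation and preserves the norm
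\[
\norm{\mu}_1=\sum_{y\in M}\norm{\mu_y}_{1,p}.
\]

We need a slowly varying partition of unity on $S$. Its existence is a form of Yu's property A \cite{YuA}.

\begin{lemma}\label{le:partition}
There are $\beta\in C_c^\infty(S)$ and a measure $\lambda$ on $S$, with bounded density with respect to $dt$, such that the functions $\chi_t(s)=\beta(ts)$ satisfy
\begin{align}\label{eq:partition}
\tfrac12\leq\norm{\chi_t(s)}_{L^p(d\lambda(t))}\leq2,\qquad\norm{\chi_t(su)-\chi_t(s)}_{L^p(d\lambda(t))}\leq\epsilon_0
\end{align}
for all $s\in S$ and $u\in Q_0$.
\end{lemma}
\begin{proof}
The group $S$ has a closed cocompact solvable subgroup $P$, namely the preimage of the solvable Iwasawa factor of the adjoint group of $S/\operatorname{Rad}(S)$. Write $S=PQ_1$ with $Q_1$ compact, and let $da$ be a right Haar measure on $P$. Choose $0\leq\varphi\in C_c(S)$ with $\int_P\varphi(as)\,da=1$ for all $s$. For a probability density $f\in C_c(P)$, define $0\leq\beta_0\in C_c(S)$ by $\beta_0(s)^p=\int_Pf(b^{-1})\varphi(bs)\,db$. Then
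\[
\beta_0(as)^p=\int_Pf(ab^{-1})\varphi(bs)\,db,\qquad a\in P.
\]
So $a\mapsto\beta_0(as)^p$ is an average of right translates of $f$, and it has integral one. For $s\in Q_1\cup Q_1Q_0$, these translates are by elements of a fixed compact set. As $P$ is amenable, Reiter's condition lets us choose $f$ so that
\[
\int_P\abs{\beta_0(asu)-\beta_0(as)}^p\,da\leq\int_P\abs{\beta_0(asu)^p-\beta_0(as)^p}\,da\leq(\epsilon_0/2)^p
\]
for $s\in Q_1$ and $u\in Q_0$. By right invariance of $da$, this holds for all $s\in S$.

For functions $\eta$ supported in a fixed compact set, $\sup_s\norm{\eta(\,\cdot\,s)}_{L^p(P)}$ is bounded by a constant times $\norm{\eta}_\infty$. So there are a smooth approximation $\beta$ of $\beta_0$ and a neighborhood $U$ of $e$ such that each function $\beta(v\,\cdot)$, $v\in U$, satisfies \eqref{eq:partition} for the measure $da$. Let $\kappa\in C_c(U)$ be a probability density, and let $\lambda$ be the image of $\kappa(v)\,dv\,da$ under $(v,a)\mapsto va$. Then \eqref{eq:partition} holds. The density of $\lambda$ is $t\mapsto\int_P\kappa(ta^{-1})\,da$. It is continuous and right $P$-invariant, hence bounded.
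\end{proof}

Fix $\beta$ and $\lambda$. Let $\Omega=\operatorname{supp}\beta$, and let $\cM_\Omega$ consist of the elements of $\cM$ supported in $\Omega$. Write $\lambda s$ for the image of $\lambda$ under $t\mapsto ts$. All the measures $\lambda s$ satisfy \eqref{eq:partition}, and their densities have a common bound.

One parameter $J$ remains free, and it will tend to infinity. From now on $C$ may depend on all the data fixed so far, but not on $J$. The symbol $o(1)$ denotes a quantity that tends to zero as $J\to\infty$, uniformly in the functions, points, radii, measures and group elements under discussion. The constant $C_0$ keeps its meaning.

For a left invariant vector field $Z$, the integrals $\int\abs{\chi_t(s)}^pdt$ and $\int\abs{Z\chi_t(s)}^pdt$ do not depend on $s$. Hence $\int\norm{\chi_t\mu_y}_{1,p}^pdt\leq C\norm{\mu_y}_{1,p}^p$. By Minkowski's inequality,
\begin{align}\label{eq:mass}
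\int_S\norm{\chi_t\mu}_1^p\,dt\leq C\norm{\mu}_1^p,\qquad\mu\in\cM.
\end{align}

Fix a Riemannian metric on $M$, with open balls $B(x,r)$, and let $v_n$ be the volume of the Euclidean unit $n$-ball. By the inverse function theorem there is a continuous map $\sigma$ from a neighborhood of the diagonal of $M\times M$ to $S$ with
\[
\sigma(x,y)y=x,\qquad\sigma(y,y)=e.
\]
For instance, take $\sigma(x,y)=\exp Z$ with $Z$ small and orthogonal to the stabilizer of $y$. For $\nu\in\cM_\Omega$ and small $r$ put
\[
\nu(x,r)=\sum_{y\in B(x,r)}\sigma(x,y)\nu_y.
\]
This is a function on the leaf $x$. Let $\varpi_J$ be the probability measure $dr/(Jr)$ on $[e^{-2J},e^{-J}]$. For large $J$, define a seminorm on $\cM_\Omega$ by
\begin{align}\label{eq:ell}
\ell_J(\nu)^p=\int\!\!\int_M\norm{\nu(x,r)}_W^p\,\frac{dx}{v_nr^n}\,d\varpi_J(r).
\end{align}

\begin{proposition}\label{po:local}
Let $\nu\in\cM_\Omega$ and $s\in S$.
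\begin{enumerate}
\item If $\nu$ is supported on one leaf, then $\ell_J(\nu)=(1+o(1))\norm{\nu}_W$. In general $\ell_J(\nu)\leq C\norm{\nu}_1$.
\item If $s\nu\in\cM_\Omega$, then $\ell_J(s\nu)^p=\ell_J(\nu)^p+o(1)\norm{\nu}_1^p$.
\item We have
\[
C_0^{-p}\ell_J(\nu)^p-o(1)\norm{\nu}_1^p\leq\int_S\ell_J(\chi_t\nu)^p\,d(\lambda s)(t)\leq C_0^p\ell_J(\nu)^p+o(1)\norm{\nu}_1^p.
\]
\end{enumerate}
\end{proposition}

The proof rests on an approximate formula for $\ell_J$ in which the Riemannian volume does not appear.

\subsection{Averaging over scales}
Let $m$ be a finitely supported positive measure on the image of $\Omega$ in $M$, of mass at most one. We say that $m$ \emph{controls} $\nu\in\cM_\Omega$ if $\norm{\nu_y}_{1,p}\leq m(\{y\})$ for all $y$. Suppose that this is the case. If $Y\subset M$ and $\tau=(\tau_z)_{z\in Y}$ is a family in $S$ such that $\tau_zz$ does not depend on $z$, put
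\[
\Theta_\nu(Y,\tau)=\frac{1}{m(Y)}\Bigl\lVert\sum_{z\in Y}\tau_z\nu_z\Bigr\rVert_W^p,
\]
with the value zero if $m(Y)=0$. This quantity is at most $C$. As a special case we write
\[
\Theta_\nu(x,r)=\frac{\norm{\nu(x,r)}_W^p}{m(B(x,r))}.
\]

For $L\geq2$ let $m_L(y,r)$ be the mass of the annulus $B(y,Lr)\setminus B(y,r/L)$. A given point lies in this annulus only when $\log r$ lies in an interval of length $2\log L$. Hence
\begin{align}\label{eq:annulus}
\int m_L(y,r)\,d\varpi_J(r)\leq\frac{2\log L}{J}.
\end{align}

\begin{lemma}\label{le:robust}
Fix $L\geq2$. Let $y\in\operatorname{supp}m$, $r\leq e^{-J}$ and $B(y,r/L)\subset Y\subset B(y,Lr)$. If all $\tau_z$ are within $o(1)$ of $e$, then
\[
\abs{\Theta_\nu(Y,\tau)-\Theta_\nu(y,r)}\leq C\,m_L(y,r)+o(1).
\]
\end{lemma}
\begin{proof}
Replacing $\tau_z$ by $\tau_y^{-1}\tau_z$, we may assume that $\tau_zz=y$. Let $z\in Y$ with $\nu_z\neq0$, and choose $s\in z\cap\Omega$. The element $g=s^{-1}\sigma(y,z)^{-1}\tau_zs$ lies in $G$ and is within $o(1)$ of $e$. The function $w=\nu(s\,\cdot)$ on $G$ is supported in the compact set $\Omega^{-1}\Omega\cap G$. Therefore
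\[
\norm{\tau_z\nu_z-\sigma(y,z)\nu_z}_W=\norm{gw-w}_W\leq o(1)\norm{w}_{W^{1,p}(G)}\leq o(1)\,m(\{z\}).
\]
The sets $Y$ and $B(y,r)$ differ only within the annulus. So their masses differ by at most $m_L(y,r)$, and the norms of the two sums differ by at most $Cm_L(y,r)+o(1)$. Finally, the function $(a,b)\mapsto a^p/b$ is Lipschitz on $\{0\leq a\leq Cb,\ b\leq1\}$, because $p\geq2$.
\end{proof}

\begin{lemma}\label{le:formula}
If $m$ controls $\nu$, then
\[
\ell_J(\nu)^p=\iint\Theta_\nu(y,r)\,dm(y)\,d\varpi_J(r)+o(1).
\]
\end{lemma}
\begin{proof}
Write $\norm{\nu(x,r)}_W^p=\int_{B(x,r)}\Theta_\nu(x,r)\,dm(y)$ and change the order of integration:
\[
\ell_J(\nu)^p=\iint\Bigl(\int_{B(y,r)}\Theta_\nu(x,r)\,\frac{dx}{v_nr^n}\Bigr)dm(y)\,d\varpi_J(r).
\]
The ball $B(y,r)$ has volume $(1+o(1))v_nr^n$. Fix $L\geq2$. The points $x$ with $d(x,y)\geq(1-1/L)r$ occupy a proportion at most $n/L+o(1)$ of this ball. For the other points $x$ we have $B(y,r/L)\subset B(x,r)\subset B(y,Lr)$, so Lemma \ref{le:robust} compares $\Theta_\nu(x,r)$ with $\Theta_\nu(y,r)$. By \eqref{eq:annulus}, the error in the asserted formula is at most $C/L+o(1)$, with $C$ independent of $L$. As $L$ is arbitrary, the lemma follows.
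\end{proof}

\subsection{Proof of Proposition \ref{po:local}}
(1) If $\nu$ is supported on the leaf $y$, then $\norm{\nu(x,r)}_W$ equals $\norm{\nu}_W$ for $x\in B(y,r)$ and is zero otherwise. This gives the first statement. The second follows by the triangle inequality.

For (2) and (3), choose $C_1\geq1$ such that multiplication by any $\chi_t$ has norm at most $C_1$ for $\norm{\cdot}_{1,p}$ on any leaf. By homogeneity we may assume that $\norm{\nu}_1=1/C_1$. Then $m(\{y\})=C_1\norm{\nu_y}_{1,p}$ defines a measure controlling $\nu$ and every $\chi_t\nu$.

(2) Here $s$ lies in the compact set $\Omega\Omega^{-1}$. So there is a fixed $L$ such that the set $Y=s^{-1}B(sy,r)$ satisfies $B(y,r/L)\subset Y\subset B(y,Lr)$ for all $y\in\operatorname{supp}m$ and all small $r$. The measure $s_*m$ controls $s\nu$. With respect to it,
\[
\Theta_{s\nu}(sy,r)=\Theta_\nu(Y,\tau),\qquad\text{where }\tau_z=s^{-1}\sigma(sy,sz)s.
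\]
Now apply Lemmas \ref{le:formula} and \ref{le:robust}, and \eqref{eq:annulus}.

(3) For $r\leq e^{-J}$, the functions $\sigma(y,z)\nu_z$ with $z\in B(y,r)$ are supported in a fixed compact neighborhood $\Omega'$ of $\Omega$. The function $\chi_t$ vanishes on $\Omega'$ unless $t\in\Omega\Omega'^{-1}$. So only such $t$ contribute, and their total mass for $\lambda s$ is at most $C$. On $\Omega'$ we have $\sigma(y,z)\chi_t=\chi_t+o(1)$, whence
\[
\norm{(\chi_t\nu)(y,r)-\chi_t\cdot\nu(y,r)}_W\leq o(1)\,m(B(y,r)).
\]
Applying Lemma \ref{le:formula} to each $\chi_t\nu$, we get
\[
\int\ell_J(\chi_t\nu)^p\,d(\lambda s)(t)=\iint\frac{\int\norm{\chi_t\cdot\nu(y,r)}_W^p\,d(\lambda s)(t)}{m(B(y,r))}\,dm(y)\,d\varpi_J(r)+o(1).
\]
By \eqref{eq:partition}, property (W3) applies on the leaf $y$. So the numerator lies between $C_0^{-p}$ and $C_0^p$ times $\norm{\nu(y,r)}_W^p$. Lemma \ref{le:formula} for $\nu$ completes the proof. \qed

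\section{Representations of $S$ restricted to $G$}\label{sec:proof}
Three steps remain.
\begin{enumerate}
\item We patch the seminorms $\ell_J$ into a seminorm on $\cM$. The whole group $S$ is bounded for it, up to a small multiple of $\norm{\cdot}_1$.
\item We replace $\norm{\cdot}_1$ in the error term by an invariant uniformly convex norm, and then add the error term to the seminorm.
\item We sum the resulting representations over $Q$ and $\epsilon$.
\end{enumerate}

\subsection{Patching the local seminorms}
For $\mu\in\cM$ and $t\in S$, put
\[
\mu^t=\beta\cdot(t\mu)=t(\chi_t\mu)\in\cM_\Omega,\qquad\cN_J(\mu)^p=\int_S\ell_J(\mu^t)^p\,d\lambda(t).
\]
Note that $(s\mu)^t=\mu^{ts}$.

\begin{proposition}\label{po:global}
There are numbers $\delta_J>0$ tending to zero such that
\begin{align}\label{eq:global}
\cN_J(s\mu)\leq C_0^2\,\cN_J(\mu)+\delta_J\norm{\mu}_1\qquad\text{for all }s\in S,\ \mu\in\cM.
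\end{align}
If $\mu$ is supported on one leaf, then
\begin{align}\label{eq:oneleaf}
(1-o(1))C_0^{-1}\norm{\mu}_W\leq\cN_J(\mu)\leq(1+o(1))C_0\norm{\mu}_W.
\end{align}
\end{proposition}
\begin{proof}
Put $\mu^{t,u}=t(\chi_t\chi_u\mu)\in\cM_\Omega$. Then
\[
\mu^{t,u}=\chi_{ut^{-1}}\,\mu^t,\qquad\mu^{u,t}=ut^{-1}\mu^{t,u}.
\]
Assume that $\norm{\mu}_1=1$. We apply in turn parts (3), (2) and (3) of Proposition \ref{po:local}, first with the measure $\lambda t^{-1}$ and last with $\lambda su^{-1}$:
\begin{align*}
\cN_J(s\mu)^p&=\int\ell_J(\mu^t)^p\,d(\lambda s)(t)\\
&\leq C_0^p\iint\ell_J(\mu^{t,u})^p\,d\lambda(u)\,d(\lambda s)(t)+o(1)\\
&=C_0^p\iint\ell_J(\mu^{u,t})^p\,d(\lambda s)(t)\,d\lambda(u)+o(1)\\
&\leq C_0^{2p}\int\ell_J(\mu^u)^p\,d\lambda(u)+o(1).
\end{align*}
The three errors are $o(1)$ times the integrals of $\norm{\chi_t\mu}_1^p$, $\norm{\chi_t\chi_u\mu}_1^p$ and $\norm{\chi_u\mu}_1^p$. By \eqref{eq:mass}, these integrals are at most $C$, uniformly in $s$. This proves \eqref{eq:global}.

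If $\mu$ is supported on one leaf, Proposition \ref{po:local}(1) gives
\[
\cN_J(\mu)^p=(1+o(1))\int\norm{\chi_t\mu}_W^p\,d\lambda(t),
\]
and \eqref{eq:oneleaf} follows from (W3).
\end{proof}

\subsection{Absorbing the error}
\begin{proposition}\label{po:rep}
There is a mixing representation $\pi$ of $S$ on a Banach space $E$ satisfying $(C_q)$, with $\norm{\pi(s)}\leq3C_0^3$ for all $s\in S$, and a unit vector $\xi\in E$ with $\norm{\pi(g)\xi-\xi}\leq2C_0^3\epsilon$ for all $g\in Q$.
\end{proposition}
\begin{proof}
Identify every leaf with $G$ by a Borel section of $S\to M$. Let $\cL$ be the space of $L^p$-functions of $(x,r)$, for the measure in \eqref{eq:ell}, with values in $(W,\norm{\cdot}')$. For $\nu\in\cM_\Omega$ let $\Lambda\nu\in\cL$ be the function $(x,r)\mapsto\nu(x,r)$. By (W1),
\[
\norm{\Lambda\nu}_\cL\leq\ell_J(\nu)\leq C_0\norm{\Lambda\nu}_\cL.
\]

Let $\cB=L^p(S,dt;\cL)$. It is a closed subspace of an $L^p$-space. Right translation, $(\pi(s)f)(t)=f(ts)$, is a mixing isometric representation of $S$ on $\cB$. The formula
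\[
(\iota\mu)(t)=\Lambda(\mu^t)
\]
defines an equivariant linear map $\iota:\cM\to\cB$. Indeed, the right side is Borel in all its variables, and $\norm{\iota\mu}_\cB\leq C\norm{\mu}_1$ by Proposition \ref{po:local}(1) and \eqref{eq:mass}.

Extend $\iota$ to the completion of $(\cM,\norm{\cdot}_1)$, and let $\cA\subset\cB$ be its image, with the quotient norm. Then $\pi$ preserves $\cA$ and its norm. Put $\cY=[\cB,\cA]_\theta$ with $\theta=1-p/q$. By Lemma \ref{le:interp}, $\pi$ restricts to a mixing isometric representation on $\cY$, and
\begin{align}\label{eq:iota}
\norm{\iota\mu}_\cY\leq C\norm{\mu}_1,\qquad\mu\in\cM.
\end{align}
All these spaces depend on $J$, but $C$ does not.

Consider on $\cB$ the seminorm $\norm{f}_\lambda=\norm{f}_{L^p(S,\lambda;\cL)}$. Since $\lambda$ has bounded density, $\norm{f}_\lambda\leq C\norm{f}_\cB$. Also
\begin{align}\label{eq:compare}
\norm{\iota\mu}_\lambda\leq\cN_J(\mu)\leq C_0\norm{\iota\mu}_\lambda.
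\end{align}
So \eqref{eq:global} gives, by continuity,
\[
\norm{\pi(s)f}_\lambda\leq C_0^3\norm{f}_\lambda+\delta_J\norm{f}_\cA,\qquad f\in\cA,\ s\in S.
\]
Now let $f\in\cY$, and write $f=f_0+f_1$ as in Lemma \ref{le:interp}(3), with $\delta=\delta_J$. For every $s\in S$,
\begin{align*}
\norm{\pi(s)f}_\lambda&\leq C\norm{f_0}_\cB+C_0^3\norm{f_1}_\lambda+\delta_J\norm{f_1}_\cA\\
&\leq C_0^3\norm{f}_\lambda+C\bigl(\norm{f_0}_\cB+\delta_J\norm{f_1}_\cA\bigr)\\
&\leq C_0^3\norm{f}_\lambda+\eta_J\norm{f}_\cY,
\end{align*}
where $\eta_J=C\delta_J^\theta$ tends to zero.

Let $E$ be the space $\cY$ with the equivalent norm
\[
\norm{f}_E=\bigl(\norm{f}_\lambda^q+\eta_J^q\norm{f}_\cY^q\bigr)^{1/q}.
\]
It is a subspace of the $\ell^q$-sum of $L^p(S,\lambda;\cL)$ and $\cY$, so it satisfies $(C_q)$ by Lemma \ref{le:interp}(1). Moreover,
\[
\norm{\pi(s)f}_E\leq C_0^3\norm{f}_\lambda+2\eta_J\norm{f}_\cY\leq3C_0^3\norm{f}_E.
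\]

Finally, regard $w\in C_c^\infty(G;\CC^N)$ as an element of $\cM$ supported on the leaf $G$. This identification is $G$-equivariant. By \eqref{eq:oneleaf}, \eqref{eq:iota} and \eqref{eq:compare},
\[
(1-o(1))C_0^{-2}\norm{w}_W\leq\norm{\iota w}_E\leq C_0\norm{w}_W+o(1)\norm{w}_{1,p}.
\]
Apply this to the vector $w_0$ of (W2), and to $gw_0-w_0$ for $g\in Q$. For $J$ large, $\xi=\iota w_0/\norm{\iota w_0}_E$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{th:main} and Corollary \ref{cor:BS}}
Choose increasing compact sets $Q_j$ whose interiors cover $G$. Apply Proposition \ref{po:rep} with $Q=Q_j$ and $\epsilon=1/j$, obtaining $\pi_j$ and $\xi_j$. The constant $C_0$ does not depend on $j$. By Lemma \ref{le:sum}, the $\ell^q$-sum of the $\pi_j$ is mixing, and it is isometric for an equivalent $q$-uniformly convex norm. After normalization, the vectors $\xi_j$ are almost invariant under $G$. This proves the theorem.

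In Corollary \ref{cor:BS}, the image of $G$ in $\operatorname{Ad}(S)$ is a linear semisimple group, so it is closed and has finite center. The same then holds for $G$, and Theorem \ref{th:main} applies. Since $G$ is closed and non-compact, it fixes no non-zero vector in a mixing representation of $S$. \qed

\section{Relative property $(T)$ and proper actions}
An affine isometric action is called \emph{proper} if the displacement of a point tends to infinity as the group element leaves compact sets. The following is the argument of Akemann and Walter \cite{AW}.

\begin{lemma}\label{le:proper}
Suppose that a connected Lie group $H$ has a mixing isometric representation $\pi$ on a uniformly convex space $E$ with almost invariant vectors. Then $H$ acts properly by affine isometries on the uniformly convex space $\ell^q(E)$, for any $1<q<\infty$.
\end{lemma}
\begin{proof}
Take increasing compact sets $Q_j$ whose interiors cover $H$, and unit vectors $\xi_j$ with $\norm{\pi(s)\xi_j-\xi_j}\leq2^{-j}$ for $s\in Q_j$. Then $b(s)=(\pi(s)\xi_j-\xi_j)_j$ is a continuous cocycle with values in $\ell^q(E)$. For each $j$, $\pi(s)\xi_j\to0$ weakly as $s\to\infty$, so $\liminf_{s\to\infty}\norm{\pi(s)\xi_j-\xi_j}\geq1$. Hence $\norm{b(s)}\to\infty$.
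\end{proof}

For the converse statements we use the following result.

\begin{theorem}[de Laat and de la Salle {\cite[Theorem B]{LS}}]\label{th:LS}
Let $G_1$ be a connected simple Lie group with finite center and real rank at least two. Every continuous affine isometric action of $G_1$ on a uniformly convex Banach space has a fixed point.
\end{theorem}

By \cite[Theorem 1.3]{BFGM}, it follows that an isometric representation of $G_1$ on a uniformly convex space with almost invariant vectors has a non-zero invariant vector.

\subsection{Proof of Theorem \ref{th:semi}}
(1) Let $\pi_0$ be the representation of $S=G\ltimes_\rho V$ given by Theorem \ref{th:main}. The maps $\alpha_i(g,v)=(g,v/i)$ are automorphisms of $S$. Let $\pi$ be the $\ell^q$-sum of the representations $\pi_0\circ\alpha_i$, $i\geq1$. It is a mixing isometric representation on a $q$-uniformly convex space $E$. For any vector $\xi$, we have $\pi_0(\alpha_i(v))\xi\to\xi$ as $i\to\infty$, uniformly for $v$ in compact subsets of $V$. Since $\alpha_i$ is the identity on $G$, and $G$ has almost invariant vectors in $\pi_0$, the group $S$ has almost invariant vectors in $\pi$.

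Averaging these vectors over $K$ and normalizing, we obtain almost invariant $K$-fixed unit vectors $v_j$. Let $w_j$ be the $K$-average of a norming functional of $v_j$. Then $\norm{w_j}=\langle v_j,w_j\rangle=1$, and
\[
\abs{\langle\pi(s)v_j,w_j\rangle-1}\leq\norm{\pi(s)v_j-v_j}.
\]
The proper action is given by Lemma \ref{le:proper}.

(2) Let $G_1$ be a higher rank factor, and let $\pi$ be an isometric representation of $G\ltimes_\rho V$ on a uniformly convex space with almost invariant vectors. Then $G_1$ fixes a vector $\xi\neq0$. The function $v\mapsto\norm{\pi(v)\xi-\xi}$ on $V$ is continuous and $G_1$-invariant. So it vanishes on the cone of all $v$ with $0\in\overline{\rho(G_1)v}$. As $\rho$ is excellent, every irreducible $G_1$-summand of $V$ has a non-zero restricted weight, and so contains a non-zero vector of this cone. Therefore the cone spans $V$, and $\xi$ is fixed by $V$. \qed

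\subsection{Proof of Theorem \ref{th:class}}
(a)$\Rightarrow$(b). Let $\tilde H$ be the identity component of the group of real points of the Zariski closure of $H$. The Lie algebras of $H$ and $\tilde H$ have the same derived algebra \cite[Corollary 7.9]{Borel}, hence the same simple factors. Write $\tilde H=G\ltimes U$, where $U$ is the unipotent radical and $G$ is the identity component of a real reductive algebraic group. Then $G$ has no higher rank factor. Let $\pi$ be the representation of $S$ given by Theorem \ref{th:main}.

Define a filtration of $\RR^m$ by $V_0=0$ and $V_i/V_{i-1}=(\RR^m/V_{i-1})^U$. It is $\tilde H$-invariant. Choose a $G$-invariant complement of $V_{i-1}$ in $V_i$, and for $t>0$ let $d_t\in S$ act on it by $t^{-i}$. Then $d_t$ commutes with $G$, and $d_tud_t^{-1}\to e$ as $t\to0$, uniformly for $u$ in compact subsets of $U$. For any vector $\xi$, the vector $\pi(d_t^{-1})\xi$ is moved by each $g\in G$ exactly as far as $\xi$ is, while
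\[
\norm{\pi(u)\pi(d_t^{-1})\xi-\pi(d_t^{-1})\xi}=\norm{\pi(d_tud_t^{-1})\xi-\xi}\to0.
\]
Hence $\tilde H$ has almost invariant vectors, and so does $H$.

(b)$\Rightarrow$(c). As $H$ is closed, the restriction to $H$ is mixing. Apply Lemma \ref{le:proper}.

(c)$\Rightarrow$(a). If (a) fails, a Levi subgroup of $H$ has a simple factor $G_1$ of real rank at least two. Being linear, $G_1$ is closed and has finite center. By Theorem \ref{th:LS} it has a fixed point in every affine isometric action of $H$ on a uniformly convex space. As $G_1$ is not compact, no such action is proper. \qed

\end{document}
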